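\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{{\mathbb R}}
\renewcommand{\S}{{\mathbb S}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\Q}{{\mathcal Q}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\jet}{jet}
\DeclareMathOperator{\dist}{dist}
\newcommand{\step}[1]{\par\smallskip\noindent$\bullet$ \emph{#1.}}
\numberwithin{equation}{section}

\begin{document}

\title[Degeneracy and stability on closed manifolds]{Sobolev and interpolation inequalities on closed manifolds: sharp bounds on degeneracy and universal stability results}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study sharp Sobolev inequalities of exponent $p>2$ on an arbitrary closed manifold, with an arbitrary potential. An optimizer has at most $N+1$ degenerate directions, where $N=2p/(p-2)$, and equality characterizes the critical inequality on the round sphere. This leads to a global quadratic stability estimate whose constants depend only on $p$. Conversely, every isolated analytic minimum in fewer than $N+1$ variables occurs, to any prescribed order. In particular, the largest nullity of a non-round Yamabe metric in dimension $d$ is exactly $d$.
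\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction and main results}\label{Sec:Intro}

A sharp functional inequality is stable when its deficit controls a distance to the optimizers. The quality of this control is decided by the second variation at an optimizer. The deficit grows quadratically where the second variation is positive, and it may grow much more slowly along the kernel. On the sphere, the kernel can be read off from spherical harmonics. On a general manifold neither the optimal constant nor the optimizers are known, and the available stability estimates involve an unknown exponent and an unknown constant. In this paper we determine how degenerate an optimizer can be, with no assumption on the geometry.

\medskip Our starting point is the family of \emph{Gagliardo--Nirenberg inequalities}
\begin{equation}\label{GN}\tag{GN}
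\int_{\S^d}|\nabla F|^2\,d\mu\ge\frac d{p-2}\big(\|F\|_p^2-\|F\|_2^2\big)\,,\qquad 2<p\le2^*\,,
\end{equation}
for the uniform probability measure on $\S^d$. Here $2^*=2d/(d-2)$ if $d\ge3$, while any finite $p>2$ is allowed if $d\le2$. For $p<2^*$, Frank~\cite{Frank} found that the deficit controls only the fourth power of the distance to the constants. Brigati, Dolbeault and Simonov~\cite{BDS} proved, with explicit constants, that this loss is confined to $d+1$ directions and that all other directions are controlled quadratically. We shall see that a splitting of this kind is a property of \emph{every} sharp Sobolev inequality.

Let $(M,g)$ be a smooth closed connected manifold of dimension $d$, and let $V\in C^\infty(M)$ be such that
\[
\|u\|^2:=\int_M\big(|\nabla u|^2+V\,u^2\big)\,dv_g
\]
is positive definite. We use this Hilbert norm on $\mathrm H^1(M)$. For $2<p\le2^*$, let $S$ be the optimal constant in
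\begin{equation}\label{Sob}\tag{S}
\D[u]:=\|u\|^2-S\,\|u\|_p^2\ge0\quad\forall\,u\in\mathrm H^1(M)\,,
\end{equation}
that is, the infimum of $\Q[u]:=\|u\|^2/\|u\|_p^2$. An \emph{optimizer} is a function $U>0$ with $\|U\|_p=1$ and $\D[U]=0$. It is a smooth solution of $-\Delta U+VU=S\,U^{p-1}$, and its \emph{nullity} is
\[
\dim\ker\big(-\Delta+V-(p-1)\,S\,U^{p-2}\big)\,.
\]
We set
\[
N:=\frac{2\,p}{p-2}\qquad\mbox{and, if $d\ge3$,}\qquad\mathsf c_d:=\frac{d-2}{4\,(d-1)}\,.
\]
Thus $N\ge d$, with equality exactly in the critical case. The \emph{Yamabe problem} corresponds to $p=2^*$ and $V=\mathsf c_dR_g$, where $R_g$ is the scalar curvature.

\begin{theorem}\label{Thm:nullity}
The nullity of any optimizer $U$ of~\eqref{Sob} is at most $N+1$. It equals $N+1$ if and only if $d\ge3$, $p=2^*$, $V=\mathsf c_dR_g$ and $(M,U^{p-2}g)$ is a round sphere.
\end{theorem}
\noindent No curvature condition is assumed, and the proof also applies to smooth positive local minimizers of $\Q$. As an illustration, suppose that the first positive eigenvalue of $-\Delta$ on $M$ has multiplicity $k>3$. Then~\eqref{GN} can hold on $M$, with this eigenvalue in place of $d$, only if $p\le2\,(k-1)/(k-3)$, which is the critical exponent of $\S^{k-1}$.

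A \emph{Yamabe metric} is a metric for which the constants minimize the Yamabe quotient. It is classical that the positive eigenvalues $\mu_1\le\mu_2\le\dots$ of its Laplacian are at least $R_g/(d-1)$. Theorem~\ref{Thm:nullity} and its quantitative form, Proposition~\ref{Prop:gap} below, add the following.

\begin{corollary}\label{Cor:Yamabe}
Let $g$ be a Yamabe metric with $R_g>0$ in dimension $d\ge3$. Then $\mu_{d+1}>R_g/(d-1)$ unless $(M,g)$ is a round sphere. In all cases
\[
\mu_{d+2}\ge\Big(1+\frac c{d^4}\Big)\,\frac{R_g}{d-1}
\]
for a numerical constant $c>0$.
\end{corollary}
\noindent By the Lyapunov--Schmidt reduction (see~\cite{CCR,ENS}), the Yamabe metrics of unit volume in a non-spherical conformal class therefore form a set of dimension at most $d$.

Our second result is global, and it does not require the existence of an optimizer.

\begin{theorem}\label{Thm:stability}
Let $m=\lfloor N\rfloor+1$. There are computable positive constants $c_p$, $\rho_p$ and $C_p$, depending only on $p$, with the following property. For every $(M,g,V)$ as above, the unit sphere of $\mathrm H^1(M)$ contains a set $\Sigma=\bigcup_i\Sigma_i$ such that
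\[
\D[u]\ge c_p\,\inf_{v\in\Sigma}\|u-v\|^2\quad\mbox{whenever}\quad\|u\|=1\,.
\]
Each $\Sigma_i$ is the image of the closed unit ball of $\R^m$ by a $1$-Lipschitz map, and no ball of radius $\rho_p$ meets more than $C_p$ of the sets $\Sigma_i$.
\end{theorem}
\noindent For $p=2^*$ the set $\Sigma$ has dimension at most $d+1$, which is the dimension of the manifold of normalized optimizers on the round sphere and cannot be lowered. So every closed manifold satisfies an inequality of Bianchi--Egnell type, with exponent $2$ and a dimensional constant, once the set of optimizers is enlarged to $\Sigma$.

Our last result shows that Theorem~\ref{Thm:nullity} is sharp for every $p$, and that it is the only restriction, at any finite order, on the behaviour of $\Q$ near an isolated optimizer.

\begin{theorem}\label{Thm:converse}
Let $d\ge3$, $2<p\le2^*$, and let $k=\lceil N\rceil$ be the largest integer smaller than $N+1$. Let $f$ be real analytic near $0\in\R^k$, with $f(0)=0$ and $f(z)>0$ for $z\neq0$, and let $K\ge2$ be an integer. Let $M_0$ be a closed connected $d$-manifold that admits a metric of positive scalar curvature. If $d\ge4$, set $M=M_0$. If $d=3$, let $M$ be the connected sum of $M_0$ with a suitable number of copies of $\S^1\times\S^2$.

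Then there are a metric $g$ on $M$, a continuous linear map $\ell:\mathrm H^1(M)\to\R\times\R^k$ and $c>0$ such that, for $V=\mathsf c_dR_g$, we have $S>0$ and the following holds. The optimizer $U$ is unique, $\ell(U)$ is a positive multiple of $(1,0)$, the nullity of $U$ is $\dim\ker f''(0)$, and
\[
\inf\big\{\Q[u]\,:\,\ell(u)=(1,z)\big\}=S+c\,f(z)+O\big(|z|^{K+1}\big)\quad\mbox{as}\quad z\to0\,.
\]
\end{theorem}
\noindent Functions of fewer variables are included by adding squares. With $p=2^*$ and $f=|z|^4$ we obtain non-round Yamabe metrics of nullity $d$ in every dimension $d\ge3$. With $f=|z|^{2j}$ and $j$ large, we see that $\Sigma$ cannot be replaced by the set of optimizers in Theorem~\ref{Thm:stability}, whichever power of the distance is used. As a by-product, this answers the question of~\cite{ENS} on arbitrarily large stability exponents.

\medskip We now place these results among earlier ones. The inequalities~\eqref{GN} are due to Bidaut-V\'eron and V\'eron~\cite{BVV} and Beckner~\cite{Beckner}. The stability problem was posed by Brezis and Lieb~\cite{BrL} and solved for the critical inequality on the sphere by Bianchi and Egnell~\cite{BE}. An explicit constant was obtained in~\cite{DEFFL}. Under lower bounds on the Ricci curvature there are qualitative results~\cite{NV} and quantitative estimates on the distribution of almost optimal functions~\cite{FV}. For the Yamabe problem on a general manifold, Engelstein, Neumayer and Spolaor~\cite{ENS} proved that the deficit controls some power of the distance to the optimizers. Their constant and exponent come from compactness and from a \L ojasiewicz inequality, and both depend on the conformal class. See~\cite{AKRW} for the attainment of that constant and~\cite{CCR} for the effect of degeneracy on the Yamabe flow.

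Higher variations of the Yamabe functional were computed by Kobayashi~\cite{Kobayashi}, and the fourth-order expansion of Section~\ref{Sec:Nullity} is the one used on spheres and on $\S^1\times\S^{d-1}$ in~\cite{Frank,BDS}. What we add is that this expansion bounds the fourth moment of every zero mode on any manifold, and that the bound is incompatible with a large kernel. A bound on the nullity that is exponential in $N$ can be extracted from the Cwikel--Lieb--Rozenblum inequality in the form given in~\cite{FLS}. We are not aware of an earlier sharp bound. The idea that a sharp Sobolev inequality can replace a curvature assumption goes back to the diameter theorem of Bakry and Ledoux~\cite{BL}, and the equality case of Theorem~\ref{Thm:nullity} is in the spirit of Obata's theorem~\cite{Obata}.

For general metrics in dimension $d\ge3$, Colin de Verdi\`ere~\cite{CdV} showed that the multiplicity of the first eigenvalue is unbounded. We borrow from him the strategy of solving a problem on a graph and transferring the solution to a manifold by transversality. Realization of finite jets in semilinear equations has been studied for other purposes, see for instance~\cite{DP}. Our gluing is close to the connected sums of scalar-flat manifolds in~\cite{Joyce}.

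\medskip Theorem~\ref{Thm:nullity} and Corollary~\ref{Cor:Yamabe} are proved in Section~\ref{Sec:Nullity}, and Theorem~\ref{Thm:stability} in Section~\ref{Sec:Global}. Section~\ref{Sec:Finite} solves a finite-dimensional version of Theorem~\ref{Thm:converse}, which is transferred to manifolds in Section~\ref{Sec:Gluing}. Two geometric constructions needed there are carried out in Appendix~\ref{App}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Bounds on degeneracy by a fourth-order expansion}\label{Sec:Nullity}

Let $U$ be an optimizer. We introduce a probability measure and a \emph{carr\'e du champ} by
\[
d\mu:=U^p\,dv_g\,,\qquad\Gamma(F):=\frac{U^{2-p}\,|\nabla F|^2}{(p-2)\,S}\,,
\]
and we let $\mathcal L\ge0$ be the operator associated with $\int\Gamma(F)\,d\mu$ in $\mathrm L^2(d\mu)$. In this section, integrals and Lebesgue norms refer to $\mu$. The equation for $U$ gives
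\begin{equation}\label{transform}
(-\Delta+V)(UF)=S\,U^{p-1}\big(F+(p-2)\,\mathcal LF\big)\,,
\end{equation}
so that~\eqref{Sob} takes the form
\begin{equation}\label{tight}
\int\Gamma(F)\ge\mathcal E_p[F]:=\frac{\|F\|_p^2-\|F\|_2^2}{p-2}\,.
\end{equation}
Let $0=\lambda_0<\lambda_1\le\lambda_2\le\dots$ be the eigenvalues of $\mathcal L$, with orthonormal eigenfunctions $\varphi_j$. Linearizing~\eqref{tight} gives $\lambda_1\ge1$. By~\eqref{transform}, the nullity of $U$ is the multiplicity of the eigenvalue $1$.

\begin{proposition}\label{Prop:gap}
Let $p_0\ge6$. There is a computable constant $c>0$, depending only on $p_0$, such that if $p\le p_0$ and $k>N+1$, then
\[
\lambda_k\ge1+c\,\Big(\frac1{N+3}-\frac1{k+2}\Big)^2\,.
\]
\end{proposition}
\noindent For a Yamabe metric we have $p\le6$, $N=d$ and $\mathcal L=-(d-1)\,\Delta/R_g$. Hence Corollary~\ref{Cor:Yamabe} follows from Theorem~\ref{Thm:nullity} and Proposition~\ref{Prop:gap}.

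\begin{proof}[Proof of Theorem~\ref{Thm:nullity} and Proposition~\ref{Prop:gap}]
Both statements come from the same test function.

\step{The expansion} If $v$ is small and $\int v=0$, Taylor's formula gives
\[
\mathcal E_p[1+v]=\int v^2+\frac{p-1}3\int v^3+\frac{(p-1)(p-3)}{12}\int v^4-\frac{(p-1)^2}4\Big(\int v^2\Big)^2+O\big(\|v\|_\infty^5\big)\,.
\]
Let $\varphi$ and $w$ be smooth with mean zero and $\int\varphi^2=1$. Set $\kappa:=\int\varphi^4$ and $B(w):=\int\big(\Gamma(w)-w^2\big)$. We apply~\eqref{tight} to $F=1\pm t\,\varphi+t^2\,w$ and average over the two signs. Odd powers of $t$ cancel, and we find
\begin{equation}\label{expansion}
0\le B(\varphi)\,t^2+\mathcal I_\varphi(w)\,t^4+O(t^6)\,,
\end{equation}
where
\[
\mathcal I_\varphi(w):=B(w)-(p-1)\int\varphi^2\,w-\frac{(p-1)(p-3)}{12}\,\kappa+\frac{(p-1)^2}4\,.
\]
Choose $w_\varphi:=\frac p4\,(\varphi^2-1)$. The chain rule gives $\int\Gamma(\varphi^2)=\frac43\int\varphi^3\,\mathcal L\varphi$, so that
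\[
B(w_\varphi)=\frac{p^2}{16}\Big(\frac\kappa3+1\Big)+\frac{p^2}{12}\int\varphi^3\,(\mathcal L\varphi-\varphi)\,,\qquad\int\varphi^2\,w_\varphi=\frac p4\,(\kappa-1)\,.
\]
Since $\frac{N+1}{N+3}=\frac{3p-2}{5p-6}$, collecting terms yields
\begin{equation}\label{key}
\mathcal I_\varphi(w_\varphi)=\frac{(3p-2)(5p-6)}{48}\,\Big(3\,\frac{N+1}{N+3}-\kappa\Big)+\frac{p^2}{12}\int\varphi^3\,(\mathcal L\varphi-\varphi)\,.
\end{equation}
If $\mathcal L\varphi=\varphi$, then $B(\varphi)=0$, and~\eqref{expansion} shows that $\mathcal I_\varphi(w)\ge0$ for all $w$ of mean zero. In particular, every normalized zero mode satisfies
\begin{equation}\label{kurtosis}
\int\varphi^4\le3\,\frac{N+1}{N+3}\,.
\end{equation}

\step{Averaging} Let $\Phi=(\varphi_1,\dots,\varphi_k)$, and let $d\omega$ be the uniform probability measure on $\S^{k-1}$. Since $\int|\Phi|^2=k$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{average}
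\int_{\S^{k-1}}\Big(\int(\omega\cdot\Phi)^4\Big)\,d\omega=\frac3{k\,(k+2)}\int|\Phi|^4\ge\frac{3\,k}{k+2}\,.
\end{equation}
If $k\ge1$ is the nullity, then~\eqref{kurtosis} applies to each $\omega\cdot\Phi$. Hence $\frac k{k+2}\le\frac{N+1}{N+3}$, that is, $k\le N+1$.

\step{The equality case} Assume that the nullity is $k=N+1$. Then $|\Phi|^2\equiv k$, and equality holds in~\eqref{kurtosis} for every $\varphi=\omega\cdot\Phi$ with $|\omega|=1$. The nonnegative functional $\mathcal I_\varphi$ vanishes at $w_\varphi$, which is therefore a critical point:
\[
2\,(\mathcal L-1)\,w_\varphi=(p-1)\,(\varphi^2-1)\,.
\]
This means that $\mathcal L(\varphi^2)=2\,\frac{N+1}N\,(\varphi^2-1)$. Comparing with $\mathcal L(\varphi^2)=2\,\varphi^2-2\,\Gamma(\varphi)$, we get $N\,\Gamma(\varphi)=k-\varphi^2$. Consider the map $X:=\Phi/\sqrt k:M\to\S^N$ and the metric $\hat g:=\frac{(p-2)S}N\,U^{p-2}g$. We have shown that
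\[
|\nabla(\omega\cdot X)|_{\hat g}^2=1-(\omega\cdot X)^2\quad\forall\,\omega\in\S^N\,.
\]
Thus $dX\,dX^*$ is the orthogonal projection onto the tangent space of $\S^N$, and $dX$ has rank $N$. Since $N\ge d$ and $N>2$, this forces $d=N\ge3$ and $p=2^*$. Moreover $X$ is a local isometry, hence a covering of $\S^d$, hence an isometry. The metric $U^{p-2}g$ is then round, with scalar curvature $(p-2)(d-1)\,S=S/\mathsf c_d$. The conformal transformation law reads $-\Delta U+\mathsf c_dR_g\,U=S\,U^{p-1}$, so that $V=\mathsf c_dR_g$. Conversely, the nullity on the round sphere is $d+1$. This proves Theorem~\ref{Thm:nullity}.

\step{The spectral gap} In this step, constants depend only on $p_0$. Let $k>N+1$, $\beta:=\frac1{N+3}-\frac1{k+2}$ and $\lambda_k=1+\eta$. We may assume that $\eta\le1$. By~\eqref{average}, some $\varphi=\omega\cdot\Phi$ satisfies $\kappa\ge3\,\frac{N+1}{N+3}+6\,\beta$. We also have $B(\varphi)\le\eta$ and $\|\mathcal L\varphi-\varphi\|_2\le\eta$.

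We claim that the remainder in~\eqref{expansion} is uniform for $w=w_\varphi$. If $\|F\|_2=1$, Jensen's inequality and~\eqref{tight} give
\[
\int F^2\log F^2\le\frac p{p-2}\,\log\|F\|_p^2\le p\int\Gamma(F)\,.
\]
By Gross' theorem~\cite{Gross}, $e^{-\tau\mathcal L}$ is a contraction from $\mathrm L^2$ to $\mathrm L^q$ when $q-1=e^{4\tau/p}$. As $\lambda_k\le2$, we obtain $\|\varphi\|_q\le(q-1)^{p/2}$ for all $q\ge2$. Next, write $\mathcal E_p[F]=\Xi\big(\int F^2,\int h(F-1)\big)$ with
\[
h(s):=\frac{|1+s|^p-(1+s)^2}{p-2}\,,\qquad\Xi(a,b):=\frac{(a+(p-2)\,b)^{2/p}-a}{p-2}\,.
\]
These functions are smooth near $s=0$ and $(a,b)=(1,0)$, uniformly in $p\in(2,p_0]$. On the whole line, $h$ differs from its Taylor polynomial of degree $5$ by at most $C\,(|s|^6+|s|^{p_0})$. The claim follows from the bound on $\|\varphi\|_{2p_0}$.

Since $(3p-2)(5p-6)\ge16$, we deduce from~\eqref{expansion} and~\eqref{key} that
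\[
0\le C\,\eta\,t^2-2\,\beta\,t^4+C\,t^6\quad\mbox{for}\quad t^2\le1/C\,.
\]
The choice $t^2=\beta/C$ gives $\eta\ge\beta^2/C^2$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Global stability with universal constants}\label{Sec:Global}

All constants in this section depend only on $p$. For $u\neq0$, set $\hat u:=u/\|u\|_p$. The weight $|\hat u|^{p-2}$ has norm $1$ in $\mathrm L^{N/2}$, and it is a H\"older continuous function of $|\hat u|\in\mathrm L^p$. We have
\begin{equation}\label{Hessian}
\tfrac12\,\D''[u](w,w)=\|w\|^2-(p-1)\,S\int_M|\hat u|^{p-2}\,w^2+(p-2)\,S\,\Big(\int_M|\hat u|^{p-2}\,\hat u\,w\Big)^2\,.
\end{equation}
By~\eqref{Sob} and H\"older's inequality, $\|\D''[u]\|\le C$. Since $\D\ge0$, it follows that $\|\D'[u]\|\le C\sqrt{\D[u]}$.

A function of small deficit need not be close to an optimizer, at least not uniformly in $(M,g,V)$. Its absolute value is however close to an optimizer for a nearby potential, and Proposition~\ref{Prop:gap} holds for all potentials. This gives the following lemma.

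\begin{lemma}\label{Lem:convex}
There are $r,\eta\in(0,1)$ with the following property. If $\|u_0\|=1$ and $\D[u_0]\le r$, then $u_0^\perp$ has a closed subspace $W$ of codimension $m=\lfloor N\rfloor+1$ such that
\[
\D''[u](w,w)\ge\eta\,\|w\|^2\quad\mbox{for all}\quad w\in W\quad\mbox{and}\quad\|u-u_0\|\le r\,.
\]
\end{lemma}

\begin{proof}
Let $r<1/4$. We write $o(1)$ for quantities bounded by $C\,r^a$ with $a=a(p)>0$. Approximating $|\hat u_0|$, we find a smooth $v>0$ with $\|v\|_p=1$, $\|v-|\hat u_0|\,\|_p\le r$ and $\|v\|^2\le(1+2r)\,S$. Set $\tau=\sqrt r$ and consider the potential $\widetilde V:=V-\tau\,S\,v^{p-2}$. Its quadratic form lies between $(1-\tau)\,\|\cdot\|^2$ and $\|\cdot\|^2$. Testing with $v$, we see that its optimal constant satisfies
\[
(1-\tau)\,S\le\widetilde S\le(1+2r-\tau)\,S<S\,.
\]
The new problem has an optimizer $U$. This is clear if $p$ is subcritical. If $p=2^*$, it follows from Aubin's theorem~\cite{Aubin}: the optimal constant never exceeds the Euclidean one, and it is attained when it is strictly smaller.

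From $\widetilde S\ge S\,\big(1-\tau\int_Mv^{p-2}\,U^2\big)$ we get $\int_Mv^{p-2}\,U^2\ge1-2\tau$. Pairing with $U^2$ shows that $\frac12\,(v^{p-2}+U^{p-2})$ has norm at least $1-\tau$ in $\mathrm L^{N/2}$. By Clarkson's inequalities, $\|v^{p-2}-U^{p-2}\|_{N/2}=o(1)$, and consequently
\[
\big\|\,|\hat u|^{p-2}-U^{p-2}\big\|_{N/2}=o(1)\quad\mbox{if}\quad\|u-u_0\|\le r\,.
\]
We apply~\eqref{transform} and Proposition~\ref{Prop:gap} to $\widetilde V$, with $k=m+1$. They provide a constant $\Lambda>p-1$ and a closed subspace $W_0\subset\mathrm H^1(M)$ of codimension $m+1$ on which $\|w\|^2\ge\Lambda\,\widetilde S\int_MU^{p-2}\,w^2$. With $\eta:=1-(p-1)/\Lambda$, identity~\eqref{Hessian} gives
\[
\D''[u](w,w)\ge\big(2\,\eta-o(1)\big)\,\|w\|^2\quad\forall\,w\in W_0\,.
\]
By homogeneity, $\D''[u](u,\cdot)=\D'[u]$, so that $\D''[u](u_0,\cdot)=o(1)$. If $w'$ is the orthogonal projection of $w\in W_0$ onto $u_0^\perp$, then for small $r$
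\[
\D''[u](w',w')\ge\eta\,\|w\|^2\ge\eta\,\|w'\|^2\,.
\]
In particular $u_0\notin W_0$, and $W:=(W_0\oplus\R\,u_0)\cap u_0^\perp$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:stability}]
We build one piece of $\Sigma$ near each function of small deficit and then select a subfamily.

\step{Local pieces} Let $0<\rho\le\rho_0$, where $\rho_0\le r/4$ is a small constant. Assume that $\|u_0\|=1$ and $\D[u_0]\le\rho^2$. Let $E$ be the orthogonal complement of $W$ in $u_0^\perp$, so that $\dim E=m$. For $e\in E$ with $\|e\|\le2\rho$, the function $w\mapsto\D[u_0+e+w]$ is $\eta$-convex on the ball of radius $r/2$ of $W$, and its gradient at $0$ is bounded by $C\rho$. If $\rho_0$ is small, it has an interior minimizer $w(e)$, with $\|w(e)\|\le C\rho$ and $\|w(e)-w(e')\|\le C\,\|e-e'\|$. As the minimum is nonnegative,
\[
\D[u_0+e+w]\ge\frac\eta2\,\|w-w(e)\|^2\,.
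\]
Let $\Sigma_\rho(u_0)$ be the radial projection of $\{u_0+e+w(e):\|e\|\le2\rho\}$ onto the unit sphere. This projection is $1$-Lipschitz outside the open unit ball. Hence $\Sigma_\rho(u_0)$ lies within distance $C_1\rho$ of $u_0$ and is a $C_1\rho$-Lipschitz image of the unit ball of $\R^m$. We require that $C_1\rho_0\le1$. If $\|u\|=1$ and $\|u-u_0\|\le\rho$, then $u=t\,(u_0+e+w)$ with $t\ge1/2$ and $\|e+w\|\le2\rho$. Therefore
\begin{equation}\label{local}
\D[u]\ge\frac\eta8\,\dist\big(u,\Sigma_\rho(u_0)\big)^2\,.
\end{equation}

\step{Covering} Fix $\rho=\rho_p:=\rho_0/(2C_1+2)$ and $\delta:=\eta\,\rho^2/128$. Let $(u_i)$ be a maximal $\rho$-separated family in the nonempty set $\{\|u\|=1,\ \D[u]\le\delta\}$, and let $\Sigma_i:=\Sigma_\rho(u_i)$. If $\D[u]\le\delta$, then~\eqref{local} applies with $u_0=u_i$ for some $i$. Otherwise we use $\dist(u,\Sigma)\le2$. The inequality follows with $c_p=\delta/4$.

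Suppose finally that a ball of radius $\rho$ meets $\Sigma_i$. If it also meets $\Sigma_j$, then $\|u_j-u_i\|\le\rho_0$. By~\eqref{local} at scale $\rho_0$, the point $u_j$ lies within distance $\rho/4$ of $\Sigma_{\rho_0}(u_i)$. These indices $j$ thus give rise to $\rho/2$-separated points of the unit ball of $\R^m$, and there are at most $C_p:=(1+4/\rho)^m$ of them.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Degenerate optimizers on finite sets}\label{Sec:Finite}

We now fix $k$, $f$ and $K$ as in Theorem~\ref{Thm:converse}. By the \L ojasiewicz inequality, we may increase $K$ so that $f(z)\ge|z|^K$ near $0$. For a smooth function $q$, we denote by $\jet q$ its Taylor polynomial of degree $K$ at $0$, without the constant term.

\subsection{Transversality}

Let $I$ be a finite set and let $\ell:\R^I\to\R\times\R^k$ be linear and onto. To a function $Q:\R^I\setminus\{0\}\to(0,\infty]$ that is constant on lines through the origin, we associate
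\[
q(z):=\inf\big\{Q(\xi)\,:\,\ell(\xi)=(1,z)\big\}\,.
\]
Indices attached to $Q$ are carried over to $q$. We say that $Q$ \emph{realizes} $f$ if:
\begin{enumerate}
\item[(i)] $Q$ attains its minimum exactly on a line $\R\,\xi_*$, where $\xi_*$ has positive entries and $\ell(\xi_*)=(1,0)$, and $Q$ is smooth near $\xi_*$ with $Q''(\xi_*)$ positive definite on $\ker\ell$;
\item[(ii)] $q$ is smooth near $0$ and $\jet q=c\,\jet f$ for some $c>0$.
\end{enumerate}
Consider a finite-dimensional family $Q_\theta$ such that $1/Q_\theta(\xi)$ is continuous in $(\theta,\xi)$ and smooth near $(\theta_*,\xi_*)$. If $Q_{\theta_*}$ satisfies (i) and $(\theta,z)$ is close to $(\theta_*,0)$, then the infimum $q_\theta(z)$ is attained at a single point, close to $\xi_*$. By the implicit function theorem, this point is smooth in $(\theta,z)$. We say that the family realizes $f$ \emph{transversally} at $\theta_*$ if $Q_{\theta_*}$ realizes $f$ and $\theta\mapsto\jet q_\theta$ is a submersion at $\theta_*$.

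\begin{lemma}\label{Lem:persist}
Assume that $Q_\theta$ realizes $f$ transversally at $\theta_*$. Let $Q^\eps_\theta$ be constant on lines, with $1/Q^\eps_\theta\to1/Q_\theta$ as $\eps\to0$, uniformly in $\xi$ and in $\theta$ near $\theta_*$. Assume that, on a fixed neighbourhood of $(\theta_*,\xi_*)$, the $\xi$-derivatives of $Q^\eps_\theta$ of every order are continuous and converge uniformly to those of $Q_\theta$. Then there are $\theta_\eps\to\theta_*$ such that $Q^\eps_{\theta_\eps}$ realizes $f$ for small $\eps$. If the convergence on that neighbourhood is smooth in $(\theta,\xi)$, the realization is transversal.
\end{lemma}

\begin{proof}
For $(\eps,\theta,z)$ close to $(0,\theta_*,0)$, the infimum $q^\eps_\theta(z)$ can be restricted to a small neighbourhood of $\xi_*$, on which $Q^\eps_\theta$ is uniformly convex along $\ker\ell$. By the implicit function theorem, $q^\eps_\theta\to q_\theta$ in $C^{K+1}$ on a fixed ball, uniformly in $\theta$, and $\jet q^\eps_\theta$ is continuous in $\theta$. Restrict $\theta$ to a slice on which $\theta\mapsto\jet q_\theta$ is a local diffeomorphism. Brouwer's theorem gives $\theta_\eps\to\theta_*$ with $\jet q^\eps_{\theta_\eps}=c\,\jet f$. Then
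\[
q^\eps_{\theta_\eps}(z)-q^\eps_{\theta_\eps}(0)\ge c\,f(z)-C\,|z|^{K+1}>0
\]
on a punctured ball that does not depend on $\eps$. Outside any fixed conical neighbourhood of $\R\,\xi_*$, the function $Q^\eps_{\theta_\eps}$ exceeds $q^\eps_{\theta_\eps}(0)$ for small $\eps$. This gives (i). The last assertion holds because being a submersion is an open condition.
\end{proof}

\subsection{A discrete interpolation inequality on the sphere}

Let $n:=k-1\ge2$ and $s:=n/N=n/2-n/p$. The assumption $k<N+1$ enters the proof through the inequality $s<1$. Let $\mu$ be the uniform probability measure on $\S^n$, and let $F_j$ be the component of $F$ in the space $\mathcal H_j$ of spherical harmonics of degree $j$. We use three known facts.

First, by~\cite{Lieb,Beckner},
\begin{equation}\label{HLS}
\|F\|_p^2\le\sum_{j\ge0}\gamma_j\,\|F_j\|_2^2\,,\qquad\gamma_j:=\prod_{i=0}^{j-1}\frac{i+n-n/p}{i+n/p}\,,
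\end{equation}
with equality exactly for the multiples of $(1-\zeta\cdot x)^{-n/p}$, $|\zeta|<1$. This is also the inequality behind the spectral estimates of~\cite{BDS}. The sequence $\gamma_j$ is increasing, with $\gamma_0=1$, $\gamma_1=p-1$ and $\gamma_j\asymp j^{2s}$.

Second, let $C_j$ be the Gegenbauer polynomial of $\mathcal H_j$, normalized by $C_j(1)=1$, and set
\[
\langle J\rangle_j:=\int_{\S^n}J(x\cdot y)\,\big(1-C_j(x\cdot y)\big)\,d\mu(y)\,.
\]
For $0<s<1$, the singular integral form of the conformal fractional Laplacian~\cite{PS} states that $\gamma_j=1+\langle J_\infty\rangle_j$, where $J_\infty(x\cdot y)$ is a positive multiple of $|x-y|^{-n-2s}$.

Third, by~\cite{BRV}, for every $L$ there is a family $X$ of at most $C\,L^n$ points of $\S^n$ whose uniform probability measure $\nu$ agrees with $\mu$ on all polynomials of degree at most $2L$.

For $F\in\R^X$ and a symmetric matrix $A$, we set
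\[
Q_A(F):=\frac{\int F\,AF\,d\nu}{\|F\|_{\mathrm L^p(\nu)}^2}\,,\qquad\ell(F):=\Big(\int F\,d\nu\,,\int x\,F\,d\nu\Big)\,.
\]

\begin{lemma}\label{Lem:discrete}
For a suitable $L$, there is a positive definite matrix $A_0$ with negative off-diagonal entries such that $Q_{A_0}$ satisfies {\rm(i)} with $\xi_*=1$, $\jet q_{A_0}=0$, and $A\mapsto\jet q_A$ is a submersion at $A_0$.
\end{lemma}

\begin{proof}
The constants below do not depend on $L$.

\step{A positive polynomial kernel} We claim that, for arbitrarily large $L$, there is a polynomial $J$ of degree at most $L$, positive on $[-1,1]$, such that $\alpha_j:=1+\langle J\rangle_j$ satisfies
\begin{equation}\label{alpha}
\alpha_j=\gamma_j\quad\mbox{if}\quad j\le K\,,\qquad\alpha_j\ge\gamma_j+c\,j^2\quad\mbox{if}\quad K<j\le L+1\,.
\end{equation}
Let $\Theta_L(\cos\vartheta)$ be the Jackson kernel, proportional to $\big(\sin(l\vartheta/2)/\sin(\vartheta/2)\big)^{2n+4}$ and of integral $1$ on $\S^n$. It is a polynomial in $\cos\vartheta$ of degree $L=(n+2)(l-1)$. The integral of $\vartheta^2\,\Theta_L$ is of order $L^{-2}$, both on $\S^n$ and on the cap $\vartheta\le1/(L+1)$. Moreover $C_j(\cos\vartheta)$ is a convex combination of the functions $\cos(i\vartheta)$ with $0\le i\le j$, and $C_j'(1)=j\,(j+n-1)/n$. Hence $0\le1-C_j(\cos\vartheta)\le j^2\vartheta^2/2$, and $1-C_j(\cos\vartheta)\ge c\,j^2\vartheta^2$ when $j\vartheta\le1$. It follows that
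\[
c_0\,j^2\le\langle L^2\,\Theta_L\rangle_j\le C\,j^2\quad\mbox{for}\quad j\le L+1\,.
\]
Let $0<\beta\le c_0/2$. As $s<1$, there is $K_1\ge K$ such that $\gamma_j\le c_0\,\beta\,j^2/2$ for $j>K_1$. By truncation and uniform approximation, there is a polynomial $J_1\ge\frac12\min J_\infty$ such that $|1+\langle J_1\rangle_j-\gamma_j|\le\beta^2$ for $j\le K_1$. For large $L$ we take
\[
J:=J_1+\beta\,L^2\,\Theta_L+\sum_{i=1}^K\pi_i\,C_i\,.
\]
For $i\ge1$, we have $\langle C_i\rangle_j\neq0$ exactly when $j=i$. So we can achieve $\alpha_j=\gamma_j$ for $j\le K$ with $\pi_i=O(\beta)$, without affecting the other $\alpha_j$. If $\beta$ is small, then $J>0$, and~\eqref{alpha} holds with $c=c_0\,\beta/2$.

\step{The matrix} Define
\[
A_0F(x):=F(x)+\int J(x\cdot y)\,\big(F(x)-F(y)\big)\,d\nu(y)\,.
\]
Its off-diagonal entries are negative. Restriction to $X$ embeds $\bigoplus_{j\le L}\mathcal H_j$ isometrically into $\mathrm L^2(\nu)$. For $F\in\R^X$, we write $F=\sum_{j\le L+1}F_j$, where $F_{L+1}$ now denotes the component orthogonal to this subspace. Since $\deg J\le L$, we have $A_0F=\sum_j\alpha_j\,F_j$. Set $|F|_A^2:=\int F\,AF\,d\nu$.

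If $F$ has only components of index at most $R$, where $1\le R\le L+1$, then $\|F\|_\infty\le C\,R^{n/2}\,\|F\|_2$. This follows from the addition formula if $R\le L$, and from the bound on the size of $X$ if $R=L+1$. By interpolation, $\|F\|_p\le C\,R^s\,\|F\|_2$. Summing over dyadic blocks and using $\alpha_j\ge c\,j^2$, we find
\begin{equation}\label{tail}
\Big\|\sum_{j\ge R}F_j\Big\|_{\mathrm L^p(\nu)}\le C\,R^{s-1}\,|F|_{A_0}\quad\forall\,F\in\R^X\,,\ R\ge1\,.
\end{equation}

\step{An estimate near the constants} For small $z\in\R^k$, let $b_z$ be the optimizer of~\eqref{HLS} close to $1$ such that $\int b_z\,d\mu=1$ and $\int x\,b_z\,d\mu=z$. It is analytic in $z$. Its Taylor term of order $j$ in $z$ is a positive multiple of $(z\cdot x)^j$, plus a polynomial of degree less than $j$ in $x$. Let $T_z$ be its Taylor polynomial of order $2K+2$. For large $L$, we have $\ell(T_z)=(1,z)$ and
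\begin{equation}\label{modes}
\|(T_z)_j\|_2\asymp|z|^j\quad\mbox{for}\quad j\le2K+2\,.
\end{equation}
Let $A_1$ be obtained from $A_0$ by replacing $\alpha_j$ by $\gamma_j$ for $j\le2K+2$. The norms $|\cdot|_{A_0}$ and $|\cdot|_{A_1}$ are uniformly equivalent. With $D_i(F):=|F|_{A_i}^2-\|F\|_{\mathrm L^p(\nu)}^2$, we have $D_0(F)\ge D_1(F)+c\,\|F_{K+1}\|_2^2$.

The function $b_z$ satisfies~\eqref{HLS} with equality, as well as the corresponding Euler--Lagrange equation. The Taylor terms of $b_z^p$ up to order $2K+2$ are integrated exactly by $\nu$. Consequently
\[
D_1(T_z)=O\big(|z|^{2K+3}\big)\,,\qquad A_1T_z-\|T_z\|_{\mathrm L^p(\nu)}^{2-p}\,T_z^{p-1}=O\big(|z|^{2K+3}\big)\quad\mbox{uniformly on }X\,.
\]
On $\ker\ell$ we have $A_1\ge\gamma_2>p-1$. By the analogue of~\eqref{Hessian} and by~\eqref{tail}, the Hessian of $D_1$ on $\ker\ell$ is at least $c\,|\cdot|_{A_0}^2$ on a ball of fixed $|\cdot|_{A_0}$-radius around $1$. For $z$ and $w\in\ker\ell$ in fixed small balls, Taylor's formula gives
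\[
D_0(T_z+w)\ge c\,|w|_{A_0}^2+c\,\|(T_z)_{K+1}+w_{K+1}\|_2^2-C\,|z|^{2K+3}\,.
\]
In view of~\eqref{modes}, after shrinking the balls we obtain
\begin{equation}\label{discretelocal}
D_0(T_z+w)\ge c\,\big(|w|_{A_0}^2+|z|^{2K+2}\big)\,.
\end{equation}

\step{The global inequality} We claim that, for large $L$, $D_0(F)>0$ for all nonconstant $F$. Otherwise there are nonconstant functions $F^L$ with $|F^L|_{A_0}=1\le\|F^L\|_{\mathrm L^p(\nu)}$, along a sequence $L\to\infty$. After extraction, each component $F^L_j$ converges in $\mathcal H_j$ to some $F_j$, and~\eqref{alpha} gives
\[
\sum_j\gamma_j\,\|F_j\|_2^2+c\sum_{j>K}j^2\,\|F_j\|_2^2\le1\,.
\]
Let $F=\sum_jF_j$. From~\eqref{tail} and the weak convergence of $\nu$ to $\mu$, we get $\|F\|_{\mathrm L^p(\mu)}\ge1$. So $F$ is an optimizer of~\eqref{HLS} and a polynomial of degree at most $K$. Hence it is constant, say $F=1$, and $|F^L-1|_{A_0}\to0$. After dividing $F^L$ by its mean, we contradict~\eqref{discretelocal}.

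We now fix a large $L$. Property (i) is established. By~\eqref{modes}, $D_0(T_z)=O(|z|^{2K+2})$, so $\jet q_{A_0}=0$. By~\eqref{discretelocal}, the point $F^z$ at which $q_{A_0}(z)$ is attained satisfies $F^z=T_z+O(|z|^{K+1})$.

\step{The submersion} The derivative of $q_A(z)$ at $A_0$ in the direction $B$ is $Q_B(F^z)$. If $Y$ is a homogeneous harmonic polynomial of degree $j\le K$, the Funk--Hecke formula gives $\int F^z\,Y\,d\nu=c_j\,Y(z)+O(|z|^{j+1})$ with $c_j>0$. Take two such polynomials $Y$ and $Y'$, and choose $B$ with $\int F\,BF\,d\nu=\int F\,Y\,d\nu\,\int F\,Y'\,d\nu$. Then $Q_B(F^z)$ is a nonzero multiple of $Y(z)\,Y'(z)$, up to terms of higher order. It therefore suffices to show that the products $Y\,Y'$ span all polynomials. As in~\cite{Calderon}, this follows by expanding
\[
(2\,\omega\cdot z)^j=\big((\omega+\mathrm i\,\omega')\cdot z+(\omega-\mathrm i\,\omega')\cdot z\big)^j
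\]
for orthonormal vectors $\omega$ and $\omega'$, because all powers of $(\omega\pm\mathrm i\,\omega')\cdot z$ are harmonic.
\end{proof}

\subsection{Realization on a graph}

For the gluing, we need a family in which only the diagonal entries vary.

\begin{proposition}\label{Prop:graph}
There are a finite connected graph, with vertex set $I$ and adjacency matrix $E$, weights $\mathsf v_a>0$ and a linear map $\ell$ with the following property. For every symmetric matrix $G$ with zero diagonal that is close enough to $E$, the family
\begin{equation}\label{model}
Q_\theta(\xi):=\frac{\mathsf A_\theta(\xi)}{\big(\sum_a\mathsf v_a\,|\xi_a|^p\big)^{2/p}}\,,\qquad\mathsf A_\theta(\xi):=\sum_a\theta_a\,\xi_a^2-\sum_{a\neq b}G_{ab}\,\xi_a\,\xi_b\,,
\end{equation}
realizes $f$ transversally at some $\theta_*\in\R^I$.
\end{proposition}

\begin{proof}
By Lemma~\ref{Lem:discrete}, there is a smooth curve $A(t)$ with $A(0)=A_0$ and $\jet q_{A(t)}=t\,\jet f$. The function $q_{A(t)}-q_{A_0}-t\,f$ is $O(t)$ in $C^{K+1}$, and its jet vanishes. Since $q_{A_0}(z)\ge q_{A_0}(0)$, for small $t>0$ we have
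\[
q_{A(t)}(z)-q_{A(t)}(0)\ge t\,\big(f(z)-C\,|z|^{K+1}\big)>0
\]
on a punctured ball that does not depend on $t$. The normalized minimizers of $Q_{A(t)}$ approach the constants as $t\to0$. So the family $Q_A$ realizes $f$ transversally at $A(t)$ for some small $t>0$, and the off-diagonal entries of $A(t)$ are still negative.

Let $I$ consist of the elements $i$ of $X$ and of the unordered pairs $e=\{i,j\}$ of distinct elements. We join each $e$ to its two elements. Write $\int F\,AF\,d\nu=\sum a_{ij}\,F_i\,F_j$, where $F_i$ are now the coordinates of $F$, and set $c_e:=-a_{ij}>0$. The positive definite form
\[
\sum_{i,j}a_{ij}\,\xi_i\,\xi_j+\sum_{e=\{i,j\}}\frac1{c_e}\,\big(\xi_e-c_e\,(\xi_i+\xi_j)\big)^2
\]
equals $\mathsf A_\theta(\xi)$ with $G=E$ and some $\theta=\theta(A)$, because the terms $\xi_i\,\xi_j$ with $i\neq j$ cancel. Take $\mathsf v_i=1/|X|$ and $\mathsf v_e=0$, and keep the same $\ell$. Minimizing in $\xi_e$ gives $\xi_e=c_e\,(\xi_i+\xi_j)$ and $q_{\theta(A)}=q_A$. Hence~\eqref{model} realizes $f$ transversally. We conclude by applying Lemma~\ref{Lem:persist} twice, first to make the weights $\mathsf v_e$ positive and then to perturb $G$.
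\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{From finite sets to manifolds}\label{Sec:Gluing}

Let $P_g:=-\Delta_g+\mathsf c_dR_g$. Recall that $P_{\tilde g}u=\Phi^{-\frac{d+2}{d-2}}\,P_g(\Phi\,u)$ if $\tilde g=\Phi^{4/(d-2)}g$. Each vertex of the graph will be represented by an almost scalar-flat sphere, and all these spheres will be attached to one very small copy of $M$. The two building blocks are constructed in Appendix~\ref{App}.

\begin{lemma}\label{Lem:piece}
For $d\ge3$ and $\mathsf v>0$, there is a smooth family of metrics $g_\tau$ on $\S^d$, for $\tau$ near $0$, which all coincide with one flat metric on some open set. The metric $g_0$ is scalar-flat, has volume $\mathsf v$, and $\mathsf c_d\int R_{g_\tau}\,dv_{g_\tau}=\tau$.
\end{lemma}

\begin{lemma}\label{Lem:hub}
Let $E$ be the adjacency matrix of a finite connected graph with at least two vertices, and let $\eta>0$. On a manifold $M$ as in Theorem~\ref{Thm:converse}, there are a metric $h$ and distinct points $x_a$, indexed by the vertices, such that $h$ is flat near each $x_a$, $P_h$ is positive definite, and its Green function satisfies $|G(x_a,x_b)-E_{ab}|\le\eta$ for all $a\neq b$.
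\end{lemma}

\begin{proof}[Proof of Theorem~\ref{Thm:converse}]
Take the graph of Proposition~\ref{Prop:graph}. Choose $h$ by Lemma~\ref{Lem:hub}, so that the proposition applies to $G_{ab}:=G(x_a,x_b)$, $a\neq b$. All estimates below are uniform for $\theta$ in a small ball around $\theta_*$, as $\eps\to0$.

\step{The metric} In flat coordinates $x$ centred at $x_a$, with $|x|<2r_0$, we have
\[
G(x_b,x)=\delta_{ab}\,\sigma\,|x|^{2-d}+H_{ab}(x)\,,\qquad\sigma:=\frac1{(d-2)\,|\S^{d-1}|}\,,
\]
where $H_{ab}$ is harmonic. Let $\S_a$ be the sphere of Lemma~\ref{Lem:piece} with $\mathsf v=\mathsf v_a$ and $\tau=\eps\,\big(\theta_a+H_{aa}(0)\big)$. If $r_0$ is small, it contains a flat ball $|y|<2r_0$. Define $\delta$ by $\delta^{d-2}=\sigma^2\,\eps$. For each $a$, we remove the balls of radius $\delta/(2r_0)$ around $x=0$ and $y=0$, and we identify the two remaining annuli by the conformal map $x=\delta\,y/|y|^2$. The resulting manifold is diffeomorphic to $M$ and carries a conformal structure.

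Consider $\Phi_b:=\sqrt\eps\,G(x_b,\cdot)$ as a conformal factor relative to $h$. Relative to the metric of $\S_a$, it is represented for $|y|\le r_0$ by
\[
\Phi_b=\delta_{ab}+\eps\,\chi(y)\,\sigma\,|y|^{2-d}\,H_{ab}\big(\delta\,y/|y|^2\big)\,.
\]
Here $0\le\chi\le1$ is a fixed cutoff, equal to $1$ for $|y|\le r_0$ and supported in $|y|<2r_0$. We use this formula to extend $\Phi_b$ to the rest of $\S_a$. Let $g$ be the metric with conformal factor $\Phi:=\sum_b\Phi_b>0$. The functions $\psi_b:=\Phi_b/\Phi$ form a smooth nonnegative partition of unity.

Outside the sets $\S_a':=\S_a\setminus\{|y|<r_0\}$ we have $P\,\Phi_b=0$. On $\S_a'$ we have $\Phi_b=\delta_{ab}+O(\eps)$ and $P\,\Phi_b=O(\eps)$. By conformal covariance,
\begin{equation}\label{small}
\|P_g\psi_b\|_\infty=O(\eps)\qquad\mbox{and}\qquad V:=\mathsf c_dR_g=\sum_bP_g\psi_b=O(\eps)\,.
\end{equation}
Computing the flux through $|y|=r_0$, we also find
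\[
\int\psi_a\,P_g\psi_b\,dv_g=\int_{\S_a'}P\,\Phi_b+O(\eps^2)=\eps\,\delta_{ab}\,\big(\theta_a+H_{aa}(0)\big)-\eps\,H_{ab}(0)+O(\eps^2)\,.
\]

Let $\Omega_a:=\S_a\setminus\{|y|<\delta/r_0\}$, and let $\Omega_0$ be the complement of $\bigcup_a\Omega_a$. On $\Omega_a$, the factor $\Phi$ is bounded above and below by positive constants. Indeed, for $|y|\le r_0$ it equals $\sigma^{-1}\,|x|^{d-2}\sum_bG(x_b,x)$, with $|x|\le r_0$. On the connected set $\Omega_0':=M\setminus\bigcup_a\{|x|\le r_0/2\}$, which contains $\Omega_0$, the metric $g$ is a fixed metric multiplied by $\eps^{2/(d-2)}$. It follows that $|\Omega_0|\to0$, $|\Omega_a|\to\mathsf v_a$ and $\|\psi_a-\mathbf 1_{\Omega_a}\|_2\to0$. With $\Psi\xi:=\sum_a\xi_a\,\psi_a$ and $\xi$ bounded, we thus have
\begin{equation}\label{limit}
\|\Psi\xi\|^2=\eps\,\mathsf A_\theta(\xi)+O(\eps^2)\,,\qquad\|\Psi\xi\|_p^p=\sum_a\mathsf v_a\,|\xi_a|^p+o(1)\,.
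\end{equation}

\step{Linear estimates} Functions on $\Omega_a$ extend across the hole with a uniform bound on the Dirichlet integral, by scale invariance. Hence $\|u-\bar u_a\|_{\mathrm L^{2^*}(\Omega_a)}\le C\,\|\nabla u\|_2$, where $\bar u_a$ is the mean over $\Omega_a$. Scale invariance also gives
\[
\|u\|_{\mathrm L^{2^*}(\Omega_0')}\le C\,\big(\|\nabla u\|_2+\|u\|_{\mathrm L^{2^*}(\Omega_0'\setminus\Omega_0)}\big)\,.
\]
Together these yield the uniform Sobolev inequality $\|u\|_{2^*}\le C\,\big(\|\nabla u\|_2+\sum_a|\bar u_a|\big)$. Let $W\subset\mathrm H^1$ be the $\mathrm L^2$-orthogonal complement of the functions $\psi_a$. For $w\in W$ we have $\bar w_a=o(\|w\|_2)$, and therefore
\begin{equation}\label{stiff}
\|w\|_{2^*}\le C\,\|\nabla w\|_2\quad\forall\,w\in W\,.
\end{equation}
For bounded $\phi$, let $w=\mathcal R\phi\in W$ solve $\int\nabla w\cdot\nabla w'=\int\phi\,w'$ for all $w'\in W$. Then $\|\nabla w\|_2\le C\,\|\phi\|_\infty$ and $-\Delta w=\phi-\Psi\zeta$ for some $\zeta\in\R^I$. Testing with $\psi_b$ and using~\eqref{small} shows that $|\zeta|\le C\,\|\phi\|_\infty$. Moser's iteration, with the uniform Sobolev inequality, gives
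\begin{equation}\label{Moser}
\|\mathcal R\phi\|_*:=\|\mathcal R\phi\|_\infty+\|\nabla\mathcal R\phi\|_2\le C\,\|\phi\|_\infty\,.
\end{equation}

\step{Uniform convergence of the reduced quotient} For $\xi\neq0$, set
\[
Q^\eps_\theta(\xi):=\frac1\eps\,\inf_{w\in W}\Q[\Psi\xi+w]\,.
\]
By~\eqref{small}, \eqref{limit} and~\eqref{stiff},
\[
\|\Psi\xi+w\|^2\ge\eps\,\mathsf A_\theta(\xi)-C\,\eps^2\,|\xi|^2+\tfrac12\,\|\nabla w\|_2^2\,.
\]
As $\mathsf A_\theta$ is positive definite, so is $P_g$. Moreover $\Q\ge c$ on $W\setminus\{0\}$, so that functions with $\xi=0$ play no role in the minimization. Since $\|\Psi\xi+w\|_p\le\|\Psi\xi\|_p+C\,\|\nabla w\|_2$, the Cauchy--Schwarz inequality gives $1/Q^\eps_\theta\le1/Q_\theta+o(1)$. The choice $w=0$ gives the reverse bound. Hence $1/Q^\eps_\theta\to1/Q_\theta$ uniformly.

\step{Smooth convergence near $\xi_*$} For $\xi$ near $\xi_*$, we have $\Psi\xi\ge\min_a\xi_a\ge c$. A positive function $u=\Psi\xi+w$ is a critical point of $\Q$ along $W$ if
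\begin{equation}\label{fixed}
w=\mathcal R\Big(-P_g\Psi\xi-V\,w+\frac{\|u\|^2}{\int u^p}\,u^{p-1}\Big)\,.
\end{equation}
On the ball $\|w\|_*\le\sqrt\eps$, the quantity $\|u\|^2$ is $O(\eps)$, with Lipschitz constant $O(\sqrt\eps)$. By~\eqref{small} and~\eqref{Moser}, the right-hand side of~\eqref{fixed} is a contraction of this ball, and its fixed point satisfies $\|w(\xi)\|_*=O(\eps)$.

Let $\lambda:=\Q[\Psi\xi+w(\xi)]=O(\eps)$. By~\eqref{stiff} and the computation~\eqref{Hessian}, the function
\[
w\mapsto\|\Psi\xi+w\|^2-\lambda\,\|\Psi\xi+w\|_p^2
\]
is uniformly convex on all of $W$. It vanishes at its critical point $w(\xi)$. So $w(\xi)$ is the unique minimizer in the definition of $Q^\eps_\theta(\xi)$, and it is nondegenerate.

The contraction argument also works for $\xi$ in a fixed small complex neighbourhood of $\xi_*$, if $\|u\|^2$ is extended bilinearly and principal branches are used for the powers. Indeed, $u$ stays in a compact subset of a narrow sector around the positive axis. This provides a holomorphic extension of $Q^\eps_\theta$, which is continuous in $\theta$ because $g$ depends smoothly on $\theta$. As in~\eqref{limit}, we have $\|u\|^2=\eps\,\mathsf A_\theta(\xi)+O(\eps^2)$ and $\int u^p=\sum_a\mathsf v_a\,\xi_a^p+o(1)$ at the fixed point. Thus the extension converges uniformly to that of $Q_\theta$. By Cauchy's estimates, so do all its $\xi$-derivatives on a smaller neighbourhood.

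\step{Conclusion} By Lemma~\ref{Lem:persist}, $Q^\eps_{\theta_\eps}$ realizes $f$ for some small $\eps$ and some $\theta_\eps$. Take the corresponding metric $g$, and extend $\ell$ to $\mathrm H^1$ by $\ell(\Psi\xi+w):=\ell(\xi)$. The optimizer $U$ exists and is unique, and
\[
\inf\big\{\Q[u]:\ell(u)=(1,z)\big\}=\eps\,q^\eps_{\theta_\eps}(z)=S+\eps\,c\,f(z)+O\big(|z|^{K+1}\big)\,.
\]
Both minimizations, first in $w$ and then in $\xi$ with $\ell(\xi)$ fixed, are nondegenerate. Hence the kernel of the Hessian of $\Q$ at $U$, modulo $\R\,U$, is isomorphic to the kernel of the Hessian of $q^\eps_{\theta_\eps}$ at $0$, which is $\ker f''(0)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix
\section{Two geometric constructions}\label{App}

\subsection{Scalar-flat spheres with a flat region}

\begin{proof}[Proof of Lemma~\ref{Lem:piece}]
On the disc $D^{d-1}$, consider $h=dt^2+b(t)^2\,g_{\S^{d-2}}$ for $0\le t\le1$, where $b=t$ near $0$, $b$ is constant near $1$, and $b>0$ on $(0,1]$. The first Dirichlet eigenvalue of $-2\,\Delta_h+R_h$ is positive if $b$ is concave, since then $R_h\ge0$. It is negative if the disc contains a rescaled long annulus of the hyperbolic space $\mathbb H^{d-1}$, where the bottom of the spectrum of this operator is $\frac12\,(d-2)^2-(d-1)(d-2)<0$. Interpolating linearly, we find a function $b$ for which the eigenvalue is zero.

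Let $a(t)$ be the positive eigenfunction, normalized by $a'(1)=-1$. It is constant near $t=0$ and odd with respect to $t=1$. Hence $g_0:=h+a^2\,d\vartheta^2$, with $\vartheta\in\R/2\pi\mathbb Z$, closes up to a smooth metric on $\S^d$ that is flat near $t=0$. Its scalar curvature is $R_h-2\,\Delta_ha/a=0$. We rescale it to have volume $\mathsf v$.

The metric $g_0$ is not Ricci-flat. Otherwise it would be real analytic~\cite{DK} and therefore flat, which is impossible on $\S^d$. The metrics $g_0-\tau\,\mathrm{Ric}_{g_0}$ coincide with $g_0$ on the flat region, and the derivative of their total scalar curvature at $\tau=0$ is $\int|\mathrm{Ric}_{g_0}|^2>0$. A change of the parameter $\tau$ completes the proof.
\end{proof}

\subsection{Green functions with prescribed values}

We use the following form of the construction of Gromov and Lawson~\cite{GL}. Positive scalar curvature is preserved by surgery in codimension at least $3$, and the metric can be left unchanged outside an arbitrarily small neighbourhood of the surgery sphere. Likewise, a punctured neighbourhood of a point can be replaced by an end that is a round half-cylinder of any sufficiently small radius.

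\begin{proof}[Proof of Lemma~\ref{Lem:hub}]
It is enough to make $h$ conformally flat near the points $x_a$, and to approximate $E$ up to a common positive factor. Indeed, a rescaling removes this factor, and a conformal factor equal to $1$ at each $x_a$ does not change $G(x_a,x_b)$.

\step{A connected sum along the graph} For each vertex $a$, let $M_a$ be a sphere with one puncture for each edge at $a$. For one of the vertices, we take in addition the connected sum with $M_0$. We equip $M_a$ with a metric of positive scalar curvature whose ends are unit half-cylinders, and we choose $x_a$ inside a cylindrical part. On an end, $P=-\partial_t^2-\Delta_{\S^{d-1}}+\beta^2$ with $\beta=(d-2)/2$. Let $G_a>0$ be the decaying Green function of $M_a$ with pole $x_a$. By separation of variables, the origin of $t$ on each end can be chosen so that, for $t\ge t_0$, the spherical mean of $G_a$ is $e^{-\beta t}$ and $G_a=e^{-\beta t}\,\big(1+O(e^{-t})\big)$, together with its derivatives. Here $t_0$ is so large that the poles lie outside the regions $t\ge t_0$.

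For each edge $\{a,c\}$, we truncate the two corresponding ends, with coordinates $t$ and $t'$, and identify them along $t_0\le t\le T-t_0$ by $t'=T-t$. With compatible orientations, the result $M_T$ is the connected sum of $M_0$ with copies of $\S^1\times\S^{d-1}$. On it, $P$ is bounded below by a positive constant that does not depend on $T$.

Let $\chi$ be a smooth function equal to $0$ near $(-\infty,t_0]$ and to $1$ on $[t_0+1,\infty)$. We multiply $G_a$ by $\chi(t')$ on each cylinder at $a$ and extend it by zero, which defines $\widetilde G_a$ on $M_T$. Then $P\,\widetilde G_a=\delta_{x_a}-r_a$, where $r_a$ is supported in the parts $t_0\le t'\le t_0+1$ of these cylinders and
\[
r_a=e^{-\beta T}\,\big((\chi''+2\,\beta\,\chi')(t')\,e^{\beta t'}+o(1)\big)\quad\mbox{as}\quad T\to\infty\,.
\]
We have $G(x_a,\cdot)=\widetilde G_a+P^{-1}r_a$. For $b\neq a$, it follows that
\[
G(x_a,x_b)=\int\widetilde G_b\,r_a+\int r_a\,P^{-1}r_b=2\,\beta\,|\S^{d-1}|\,e^{-\beta T}\,\big(E_{ab}+o(1)\big)\,.
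\]
Indeed, the second integral is $O(e^{-2\beta T})$, and only the cylinder joining $a$ to $b$, if there is one, contributes to the first. We fix a large $T$. This proves the lemma if $d=3$.

\step{Removal of the handles} If $d\ge4$, we recover $M_0$ from $(M_T,h)$ by surgery on finitely many circles, which have codimension $d-1\ge3$. We may assume that they avoid disjoint small balls $B_a$ around the points $x_a$. For any thin tubular neighbourhood $O$ of the circles, we obtain a metric $h'$ of positive scalar curvature on $M_0$ that agrees with $h$ on $M_T\setminus O$.

By conformal flatness and the mean value property, there is $\phi_a\in C_c^\infty(B_a)$ such that $\int\phi_a\,u=u(x_a)$ whenever $Pu=0$ in $B_a$. For both metrics and $a\neq b$, we then have $G(x_a,x_b)=\int\phi_a\,P^{-1}\phi_b$. If $\phi$ is a linear combination of the $\phi_a$, then
\[
\int\phi\,P_{h'}^{-1}\phi=\sup_u\Big(2\int\phi\,u-\int\big(|\nabla u|^2+\mathsf c_dR_{h'}\,u^2\big)\Big)\,.
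\]
We bound this supremum from below by restricting to functions supported in $M_T\setminus O$. Since $R_{h'}>0$, we bound it from above by integrating over $M_T\setminus O$ only. As $O$ shrinks, the lower bound tends to $\int\phi\,P_h^{-1}\phi$, because the circles have zero capacity. So does the upper bound: its maximizers have bounded energy, and a subsequence converges weakly away from the circles to a function of finite energy, which belongs to $\mathrm H^1(M_T)$. By polarization, the values $G(x_a,x_b)$ for $h'$ converge to those for $h$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
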